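\documentclass[11pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{rmk}[theo]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\PP}{\mathbb P}
\newcommand{\GG}{\mathbb G}
\newcommand{\cN}{\mathcal N}
\newcommand{\cX}{\mathcal X}
\newcommand{\cD}{\mathcal D}
\newcommand{\cS}{\mathcal S}
\newcommand{\cG}{\mathcal G}
\newcommand{\cT}{\mathcal T}
\newcommand{\e}{\varepsilon}
\newcommand{\ii}{\mathrm i}
\newcommand{\jap}[1]{\langle #1\rangle}
\newcommand{\ad}{\operatorname{ad}}

\title{\textbf{Typical small solutions to the NLS equation\\ without external parameters are almost-periodic}}
\author{Claude}
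\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the NLS equation on the circle with an analytic nonlinearity and a fixed convolution potential, which may be zero. When the cubic term is present, we prove that most full-dimensional tori of the linear equation persist at small amplitude, as soon as the amplitudes decay faster than a fixed power. We also prove that small Gaussian initial data of high but finite Sobolev regularity give almost-periodic solutions with probability tending to one. For the quintic equation the same results hold for almost every potential, however smooth. For every potential, including zero, they hold with probability bounded away from zero.
\end{abstract}

\section{Introduction}

Near an elliptic equilibrium, a Hamiltonian PDE on a compact domain is a system of infinitely many weakly coupled oscillators. Without the coupling each solution winds on an invariant torus, which typically has one angle for each oscillator. For finitely many oscillators, KAM theory shows that most of these tori survive a small non-degenerate coupling. For PDEs the theory is well developed for finite-dimensional tori (see ref.~\cite{KP} for the nonlinear Schr\"odinger (NLS) equation), but these fill a null set. The true analogue of the classical theorem would say that a typical small solution of a \emph{fixed} equation lies on a full-dimensional torus. Such a solution is \emph{almost-periodic}, that is, a uniform limit of trigonometric polynomials in time.

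There are two main obstacles. First, without external parameters the frequencies can only be moved by the actions, which decay as the mode grows. Second, the usual Diophantine conditions cost a fixed number of space derivatives at each step of the iteration, and this excludes polynomially decaying actions. The fate of tori with such actions is Problem 7.1 in Kuksin's survey \cite{Ku}.

We consider the equation
\begin{equation}\label{nls}
\ii u_t-u_{xx}+T_Vu+f(\e|u|^2)u=0,\qquad x\in\T:=\R/2\pi\Z ,
\end{equation}
where $f$ is real analytic near the origin, $f(0)=0$, and $T_Ve^{\ii jx}=V_je^{\ii jx}$. The real sequence $V$ is fixed and satisfies $\|V\|_\infty\le1/4$ throughout. Taking $\e>0$ small amounts to looking at small solutions. The closest earlier results are the following.
\begin{itemize}
\item For the quintic equation and most $V\in\ell^\infty$, Bourgain \cite{Bo} constructed full-dimensional Gevrey tori. Cong \cite{Co} lowered the decay to $e^{-(\log|j|)^\sigma}$, $\sigma>2$. Finite regularity was reached in ref.~\cite{BMP} for tori built on sparse sets of modes.
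\item Corsi, Gentile and Procesi \cite{CGP} proved, again for the quintic equation, that each Gevrey torus persists for most $V$ with $|V_j|\lesssim|j|^{-N}$. Here $N$ is arbitrary, but the threshold on $\e$ tends to zero as $N\to\infty$. With Biasco \cite{BCGP} they showed that these solutions account for most small Gevrey data.
\item For $V=0$ and $f'(0)\ne0$, Bernier, Gr\'ebert and Robert \cite{BGR} found infinite-dimensional tori on sparse sets of modes, and Bernier and Procesi \cite{BP} found full-dimensional ones. The actions of the latter decay super-exponentially, and the tori are not typical. For typical data, stability was known over long finite times \cite{BFG}; the problem for infinite times is described as open in ref.~\cite{BP}.
\end{itemize}
Informally, we prove the following.
\begin{quote}
\emph{Fix equation \eqref{nls} with $f'(0)\ne0$, for instance with $V=0$. Then most small initial data of sufficiently high finite regularity lie on full-dimensional invariant tori, close to those of the linear equation.}
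\end{quote}

To be precise, set $\jap j:=\max\{1,|j|\}$ and $\Lambda_j:=j^2+V_j$. Let $\cN$ be the set of finitely supported $\nu\in\Z^\Z$ with $\sum\nu_j=\sum j\nu_j=0$, and write $|\nu|:=\sum|\nu_j|$. We distinguish three cases:
\begin{itemize}
\item[(A)] $f'(0)\ne0$;
\item[(B)] $f'(0)=0\ne f''(0)$, and $\Lambda\cdot\nu\ne0$ for all $\nu\in\cN$ with $|\nu|=6$;
\item[(C)] $f'(0)=0\ne f''(0)$, with no further condition on $V$.
\end{itemize}
The equation of ref.~\cite{CGP} corresponds to $f(t)=\pm t^2$. Finally let $w_j:=e^{\beta|j|^\alpha}$, with $\alpha\in(0,1]$ and $\beta\ge0$.

\begin{theo}[\textbf{Main Theorem}]\label{main}
Let $r\ge10^8$ and $0<a_j\le C\jap j^{-r}w_j^{-5}$. Let $c_j$, $j\in\Z$, be independent and uniformly distributed in the discs $|c_j|\le a_j$. For every $\delta>0$ there are $\bar\e>0$ and $p_0>0$, with $p_0\ge1-\delta$ in cases {\rm(A)} and {\rm(B)}, such that the following holds for all $\e\in(0,\bar\e)$. With probability at least $p_0$ there exist $\omega\in\R^\Z$ and a continuous injective map $U:\T^\Z\to H^1(\T)$ such that
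\begin{enumerate}
\item $t\mapsto U(\varphi+\omega t)$ solves \eqref{nls} for every $\varphi\in\T^\Z$;
\item the Fourier coefficients of $U$ satisfy $|U_j(\varphi)-c_je^{\ii\varphi_j}|\le\delta\jap j^{-r}w_j^{-1}$;
\item $\|\omega-\Lambda\|_\infty\le\delta$, and the numbers $\omega_j-\omega_0$, $j\ne0$, are rationally independent.
\end{enumerate}
In cases {\rm(A)} and {\rm(B)} the discs may be replaced with the annuli $a_j/2\le|c_j|\le a_j$.
\end{theo}

Here $\T^\Z$ carries the product topology. The tori are also typical in phase space.

\begin{theo}[\textbf{Typical initial data}]\label{gauss}
Let $S\ge10^8+1$ and
\[
u(x,0)=\sum_{j\in\Z}g_j(1+j^2)^{-S/2}e^{\ii jx},
\]
where the $g_j$ are independent standard complex Gaussians. For every $\delta>0$ there are $\bar\e>0$ and $p_0>0$, with $p_0\ge1-\delta$ in cases {\rm(A)} and {\rm(B)}, such that the following holds for all $\e\in(0,\bar\e)$. With probability at least $p_0$ the datum lies on a torus $U(\T^\Z)$ satisfying items 1--3 above, for some $c$, with $r=S-1/4$ and $\beta=0$. In particular the solution is global and almost-periodic in $H^{S-1}$, and
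\[
\sup_{t\in\R}\,\sup_{j\in\Z}\,\jap j^{S-1/4}\big||u_j(t)|-|u_j(0)|\big|\le2\delta .
\]
\end{theo}

\begin{rmk}
Taking $a_j=e^{-b\jap j^\alpha}$ and $\beta=b/6$ gives solutions which are Gevrey, or analytic, in $x$. Condition (B) holds almost surely whenever the $V_j$ are independent and have no atoms, whatever their decay. Thus the restriction of ref.~\cite{CGP} to finitely smooth potentials is removed, and case (C) covers $V=0$. The quantifiers are different, however: ref.~\cite{CGP} treats every $c$ and most $V$, while we fix $V$ and take $c$ at random. We also lose a fixed factor in the Gevrey constant.
\end{rmk}

\begin{rmk}
Taking annuli, $a_j=\jap j^{-r}$ and $\delta=1/4$ gives tori on which $\frac14\jap j^{-r}\le|u_j|\le\frac54\jap j^{-r}$ for all $j$. This answers Kuksin's problem for \eqref{nls}, for large $r$. Tong and Li \cite{TL} gave an example where polynomially decaying tori do not persist. Their potential has size about $1$ and creates four-wave near-resonances, which $\|V\|_\infty\le1/4$ rules out.
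\end{rmk}

\begin{rmk}
The exponent $10^8$ has not been optimized. In case (C) we do not claim that the probability tends to one. For $V=0$ the resonant terms of degree six have the same order as the twist, and they are known to produce exchanges of energy \cite{GT}.
\end{rmk}

The proof has three steps. We first remove the monomials with large divisors, following an idea of ref.~\cite{BGR}, and show that the remaining coefficients have limits when the index of an action tends to infinity. Related properties are central in refs.~\cite{EK,CGP,BP}; in particular the need for a dimension-free control of the twist was identified, and met for super-exponential decay, in ref.~\cite{BP}. Next we encode this information in a weighted $\ell^p$ quasi-norm with $p<1$. Its weight refines Bourgain's device \cite{Bo} of treating the two largest modes separately. Finally we run a KAM iteration in which the actions are revealed one scale at a time.

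The main novelty is that this iteration uses no Diophantine condition. At each scale the resonant terms are kept, and Markov's inequality shows that they are small. Fractional moments are a familiar tool in localization theory \cite{AM}, and they are applied to the divisors of a single normal form step in ref.~\cite{TL}.

\section{Functional setting and scheme of the proof}

Write $I_j:=u_j\bar u_j$ and $\int_0^tf=\sum_{n\ge2}f_nt^n$. Then \eqref{nls} reads $\dot u=X_H(u):=\ii\partial_{\bar u}H$, with
\[
H=\Lambda\cdot I+\sum_{n\ge2}\e^{n-1}f_n\int_\T|u|^{2n}\frac{dx}{2\pi}.
\]
We set $\{F,G\}:=\ii\sum_j(\partial_{u_j}F\,\partial_{\bar u_j}G-\partial_{\bar u_j}F\,\partial_{u_j}G)$ and $\ad_\chi:=\{\cdot,\chi\}$. The flow of $X_\chi$ is $\Phi^\tau_\chi$, and $\Phi_\chi:=\Phi_\chi^1$. For $r'\ge2$, let $\cX_{r'}$ be the convolution algebra with norm
\[
|u|_{r'}:=\sup_j\jap j^{r'}w_j|u_j| .
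\]
In statements about analyticity $u$ and $\bar u$ are independent variables, and bounds on $u$ are meant for $\bar u$ too. We fix once and for all
\[
s:=1000,\qquad p:=1/60,\qquad\eta:=10^{-4}.
\]

\begin{defi}[\textbf{Legs of a monomial}]
For $\nu\in\cN$ set $u^\nu:=\prod u_j^{\nu_j^+}\bar u_j^{\nu_j^-}$ and $\Delta:=\sum j^2\nu_j$. A \emph{monomial} with \emph{harmonic} $\nu$ is a product $\mu=u^\nu I_{k_1}\cdots I_{k_d}$. It has $|\nu_j|$ \emph{unpaired legs} of size $\jap j$ for each $j$, and two \emph{paired legs} of size $\jap{k_i}$ for each $i$. Its \emph{order} is half the number of legs. We call $N_1\ge N_2\ge\dots$ the sizes of the legs, continued by ones, and put $\pi_k:=\prod_{i\ge k}N_i$. We call $m$ the largest size of an unpaired leg, with $m=1$ if $\nu=0$.
\end{defi}

\subsection{First step: a regularizing normal form}

\begin{prop}\label{reg}
Let $\gamma\in(0,1)$. There are real polynomials $\chi_n,P_n$ of order $n\ge2$ with the following properties. On any given ball of $\cX_{r'}$, for $\e$ small, the map $\Theta:=\lim_n\Phi_{\e\chi_2}\circ\dots\circ\Phi_{\e^{n-1}\chi_n}$ is analytic, injective, symplectic and $O(\e)$-close to the identity, and
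\[
H\circ\Theta=\Lambda\cdot I+\sum_{n\ge2}\e^{n-1}P_n .
\]
Up to the first $n$ with $f_n\ne0$, the polynomial $P_n$ is the part of $f_n\int|u|^{2n}dx/2\pi$ with $|\Lambda\cdot\nu|<\gamma n^5$. For all $n$, the coefficient $c(\mu)$ of a monomial $\mu$ in $P_n$ satisfies, with $C=C(f,\gamma)$:
\begin{itemize}
\item[\rm(a)] $c(\mu)=0$ unless $|\Delta|\le2n^5$;
\item[\rm(b)] $|c(\mu)|\le C^n\pi_5(\mu)^2$;
\item[\rm(c)] $|c(\mu I_j)-c(\mu I_{j'})|\le C^n\pi_3(\mu)^4/\jap j$, if $\jap j\le\jap{j'}$ and $\mu$ involves neither $j$ nor $j'$.
\end{itemize}
\end{prop}

\subsection{Second step: a quasi-norm for the normal form}

We enlarge $\Z$ to a set $\Z_*$ by adding a \emph{starred index} $K^*$, of size $\jap{K^*}:=K$, for each $K=1,2,4,\dots$ A summable sequence $x$ is extended to $\Z_*$ by $x_{K^*}:=\sum_{\jap j\ge K}x_j$. In particular $M:=I_{1^*}$ is the mass. We set
\[
|x|_*:=\sum_{k\in\Z_*}\jap k^{2s}|x_k|\le3\sum_{j\in\Z}\jap j^{2s}|x_j| .
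\]
From now on, monomials may contain factors $I_k$ with $k\in\Z_*$.

\begin{defi}[\textbf{Weight}]
Set $g:=N_5$ if $\mu$ has a factor $I_j^2$ with $j\in\Z$ and $\jap j=N_1$, and $g:=N_1$ otherwise. The \emph{weight} of $\mu=u^\nu I_{k_1}\cdots I_{k_d}$ is
\[
W(\mu)=W(\nu,\mathbf k):=g\,\Big(N_1^2\max\{N_3,\sqrt m\}\max\{N_4,\sqrt m\}\,m^{-1/4}\Big)^s .
\]
\end{defi}

\begin{defi}[\textbf{Series and quasi-norm}]
A \emph{series} with centre $\zeta\in[0,\infty)^\Z$, $|\zeta|_*<\infty$, is an expression
\[
F=\sum_{\nu\in\cN}u^\nu F_\nu(y),\qquad F_\nu(y)=\sum_{d\ge0}\sum_{\mathbf k\in\Z_*^d}F_{\nu,\mathbf k}\,y_{k_1}\cdots y_{k_d},\qquad y:=I-\zeta,
\]
with coefficients symmetric in $\mathbf k$. Given $\rho>0$, $\sigma\in[0,1]$ and radii $R_j>0$ such that
\begin{equation}\label{radii}
R_j^2\ge\zeta_j+\rho\jap j^{-2s},
\end{equation}
we put $R^\nu:=\prod R_j^{|\nu_j|}$ and
\[
|F|_\nu:=R^\nu\sum_{d\ge0}e^{\sigma(|\nu|+d)}\rho^d\sup_{\mathbf k\in\Z_*^d}\frac{W(\nu,\mathbf k)\,|F_{\nu,\mathbf k}|}{\jap{k_1}^{2s}\cdots\jap{k_d}^{2s}},\qquad\|F\|:=\Big(\sum_{\nu\in\cN}|F|_\nu^p\Big)^{1/p}.
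\]
\end{defi}

One has $\|F+G\|^p\le\|F\|^p+\|G\|^p$ and $\sum_\nu|F|_\nu\le\|F\|$. Different series can define the same function, so each Hamiltonian below comes with a chosen series. A series is \emph{real} if $F_{-\nu,\mathbf k}=\overline{F_{\nu,\mathbf k}}$. We write $\jap F$ for its part with $\nu=0$, and call it \emph{integrable} if $F=\jap F$. If $Z$ is integrable and $Z_d$ is its part of degree $d$ in $y$, we set $\|Z\|^{(2)}:=\sum_{d\ge2}d\,\|Z_d\|$. The symbols $\nabla Z$ and $d^2Z$ refer to $Z$ as a function of $(I_j)_{j\in\Z}$.

\begin{prop}\label{finite}
Each $P_n$ is given by a real series with centre $0$ such that, for all $\bar\rho\ge1$, one has $\|P_n\|\le(C\bar\rho)^n$ for the parameters $\rho=\bar\rho$, $R_j=\sqrt{\bar\rho}\jap j^{-s}$, $\sigma=1$.
\end{prop}

\subsection{Third step: a multiscale KAM theorem}

Let $r\ge10^8$. We consider random actions $\xi_j$ with a law $\PP$ of the following kind.
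\begin{itemize}
\item[(H)] The $\xi_j$ are independent. Each has a positive monotone density on a compact interval $J_j\subset[0,\infty)$, with $\max J_j\le C_0|J_j|$ and $\max J_j\le C_0\jap j^{-2r}w_j^{-10}$. Conditionally on $\xi_j\in J$, for any interval $J\subset J_j$, the density is at most $C_0\jap j/|J|$.
\end{itemize}
This holds for $\xi_j=|c_j|^2$ in Theorem \ref{main}.

\begin{defi}[\textbf{Boxes}]
For $\rho$ small, bisect each $J_j$ repeatedly until the pieces have length at most $\ell_j(\rho):=\rho\jap j^{-2s-2}/60$. A \emph{box of scale} $\rho$ is a product $B=\prod B_j$ of such pieces. We call $\cS(\rho)$ the set of $j$ for which $J_j$ has been bisected at least once. With $B$ we associate its centre $\zeta$, the parameters
\[
\sigma:=\frac1{\log(1/\rho)},\qquad R_j:=\max\big\{4w_j\sqrt{\max B_j},\ 2\rho^{2/5}\jap j^{-s}\big\},
\]
the corresponding quasi-norm $\|\cdot\|_B$, and the complex domains
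\[
\cD_B(t):=\{u\in\cX_{s+1}:\ w_j|u_j|\le tR_j\ \ \forall j,\ \ |I-\zeta|_*\le t\rho\},\qquad0<t\le1 .
\]
We write $\|\cdot\|_{B+}$ for the quasi-norm with $1.01\,\sigma$ in place of $\sigma$.
\end{defi}

A box has $|\cdot|_*$-diameter at most $\rho/4$, so $\cD_B(1/4)$ contains all real $u$ with $I(u)\in B$. The sets $\cS(\rho)$ are finite and increase to $\Z$ as $\rho\to0$. On $\cS(\rho)$ one has $\jap j^{2r-2s-2}\le C/\rho$, and hence, for $\rho$ small,
\begin{equation}\label{few}
\sum_{j\in\cS(\rho)}\frac{\jap j}{\ell_j(\rho)}\le\rho^{-1-\eta}.
\end{equation}
Writing $\frac12=\frac25+\frac1{10}$ and using (H), we also get, for any $\varrho\ge\rho$,
\begin{equation}\label{smallR}
\max B_j\le C_0\varrho\quad\Longrightarrow\quad R_j\le C\varrho^{2/5}\jap j^{-s}.
\end{equation}

\begin{theo}[\textbf{Multiscale KAM Theorem}]\label{kam}
Assume {\rm(H)}, fix $\kappa\in(0,1)$, and let $\rho$ be small enough. Let $B$ be a box of scale $\rho$ and $\mathcal H=\tilde\Lambda\cdot I+Z+P$. Here $\tilde\Lambda$ is any real sequence with $\tilde\Lambda_j=O(\jap j^2)$, the series $Z,P$ are real with finite quasi-norm, and $Z$ is integrable. Put $\Omega(\xi):=\tilde\Lambda+\nabla Z(\xi)$ and assume:
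\begin{itemize}
\item[\rm(K1)] $\|Z\|^{(2)}_B\le\rho^{2-\eta}$ and $\|P\|_B\le\rho^{2.1}$;
\item[\rm(K2)] there are reals $D_j$, at most one of them positive, with $\kappa\le|D_j|\le1/\kappa$, such that
\[
\Big|d^2Z(\xi)[x,x']-\sum_jD_jx_jx_j'\Big|\le\frac\kappa{40}\|x\|_2\|x'\|_2
\]
for all $\xi\in B$ and all finitely supported $x,x'$ with zero sum;
\item[\rm(K3)] $|\Omega(\xi)\cdot\nu|\ge2$ for all $\xi\in B$ and all $\nu\in\cN$ with $|\nu|=4$.
\end{itemize}
Then there are a compact set $\cG\subset B$ with $\PP(\cG\,|\,B)\ge1-\rho^\eta$, and a continuous real map $\Psi$ from $\cT:=\{v:(|v_j|^2)_j\in\cG\}$ to $\cD_B(1/2)$, such that:
\begin{enumerate}
\item $|\Psi(v)-v|_r\le\rho^\eta$, and $I_j(\Psi(v))$ is interior to $B_j$ for $j\in\cS(\rho)$;
\item for each $\xi\in\cG$, the map $\Psi$ is injective on the torus $\{I=\xi\}$, and there is $\omega$ such that $t\mapsto\Psi((e^{\ii\omega_jt}v_j)_j)$ solves $\dot u=X_{\mathcal H}(u)$ for all $v$ in this torus;
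\item $\|\omega-\Omega(\xi)\|_\infty\le\rho$, and the $\omega_j-\omega_0$, $j\ne0$, are rationally independent.
\end{enumerate}
\end{theo}

Now let $\GG$ be the Gaussian measure of Theorem \ref{gauss}. Let $\PP$ be the law of the actions under $\GG$, conditioned on the event that $|g_j|^2\le C_1\jap j^{1/2}$ for all $j$. The probability of this event tends to one as $C_1\to\infty$. An exponential law of rate $b$ conditioned on an interval $J$ has density at most $b+1/|J|$. Hence (H) holds with $r=S-1/4$ and $\beta=0$.

\begin{prop}\label{transport}
In this setting $\GG(\Psi(\cT))\ge(1-\rho^\eta)\GG(\cT)$. Moreover, let $A$ be a compact set of real points of $\cX_{s+1}$, contained in a fixed ball of $\cX_r$. Then $\GG(\Theta(A))\ge(1-C\e)\GG(A)$. If also $A\subset\cD_B(1/2)$ and $\chi$ is real with $\|\chi\|_B\le\rho^{1.05}$, then $\GG(\Phi_\chi(A))\ge(1-\rho^\eta)\GG(A)$.
\end{prop}

\subsection{Conclusion of the proof}

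Let $q=1$ in case (A) and $q=2$ otherwise, and take $\gamma<3^{-5}$. By Lemma \ref{arith}, $P_{q+1}$ has no harmonic with $|\nu|=4$. We rescale time by dividing $H\circ\Theta$ by $f_{q+1}\e^q$. This gives $\tilde\Lambda\cdot I+Z+P^\circ+P^\e$, where $\tilde\Lambda=\Lambda/(f_{q+1}\e^q)$, the series $P^\e$ collects the orders $n>q+1$, and
\begin{align*}
Z&=2M^2-\sum I_j^2,&P^\circ&=0&&\text{if }q=1,\\
Z&=6M^3-9M\sum I_j^2+4\sum I_j^3,&P^\circ&=\sum_{|\nu|=6,\ |\Lambda\cdot\nu|<3^5\gamma}b_\nu u^\nu&&\text{if }q=2 .
\end{align*}
The numbers $b_\nu$ do not depend on $\gamma$.

Fix $\bar\rho$ large, and call \emph{reference norm} the quasi-norm of Proposition \ref{finite}. By Lemma \ref{centre} and \eqref{smallR}, it dominates $\|\cdot\|_{B+}$ for every box. In this norm $Z$ is finite, so that $\|Z\|^{(2)}_{B+}\le C\rho^2$, and $\|P^\e\|\le C_\gamma\e$. By dominated convergence, as $\gamma\to0$ the series $P^\circ$ tends to its part $P^{\rm res}$ with $\Lambda\cdot\nu=0$. We choose $\kappa$, $\rho$, $\gamma$ and $\e$ small, in this order. Then (K3) holds by Lemma \ref{arith}, and
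\[
\|P^\circ+P^\e-P^{\rm res}\|_{B+}\le\rho^3 .
\]

On vectors with zero sum $d^2Z(\xi)$ is diagonal. Its entries are $-2$ if $q=1$, and $24\xi_j-18\sum_i\xi_i$ if $q=2$. At most one entry is positive, and almost surely the entries are bounded away from zero. They vary by $O(\rho)$ on a box. Hence (K2) holds on boxes of total probability at least $1-\delta/4$.

In cases (A) and (B) one has $P^{\rm res}=0$, so Theorem \ref{kam} applies to all these boxes. We set $\chi_0:=0$.

In case (C) we use only the box with $\max J_0\in B_0$ and $0\in B_j$ for $j\ne0$. It satisfies (K2), and its probability is positive and independent of $\e$. By \eqref{smallR}, $R_j\le C\rho^{2/5}\jap j^{-s}$ for $j\ne0$. By Lemma \ref{arith}, the harmonics of $P^{\rm res}$ have $|\nu_0|\le2$. Thus $\|P^{\rm res}\|_{B+}\le C\rho^{8/5}$, and the part with $\nu_0=0$ is $O(\rho^{12/5})$. For the remaining harmonics of $P^{\rm res}$ one has
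\[
\Omega(\zeta)\cdot\nu=-6\nu_0\zeta_0^2+O(\rho).
\]
We remove them by Lemma \ref{elim}, with $\Gamma$ independent of $\rho$. The generator $\chi_0$ is $O(\rho^{8/5})$ and the new perturbation is $O(\rho^{11/5})$. So Theorem \ref{kam} applies again.

In all cases set $U(\varphi):=\Theta\circ\Phi_{\chi_0}\circ\Psi((c_je^{\ii\varphi_j})_j)$ and multiply the frequencies by $f_{q+1}\e^q$. The maps $\Theta$ and $\Phi_{\chi_0}$ are symplectic and injective, and they are close to the identity in $\cX_r$ by Proposition \ref{reg} and Lemma \ref{flow}. This proves Theorem \ref{main}. The sets $\Psi(\cT)$ coming from different boxes are disjoint, by item 1 of Theorem \ref{kam}. Therefore Proposition \ref{transport}, with $C_1$ large, gives Theorem \ref{gauss}. \qed

\section{A few comments on the strategy}

\subsection{Why no derivatives are lost}

This subsection is informal. Suppose that the actions are known with precision $\rho$ and that the perturbation has size $\rho^{2.1}$, slightly smaller than the twist. When we reveal the actions with precision $\lambda\rho$, we must make the perturbation smaller by a factor $\lambda^{2.1}$.

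Non-resonant harmonics are removed by a change of variables. A harmonic involving a mode which is excited at this scale is resonant with probability at most a small power $\lambda^a$. In $\ell^1$ the resonant part would then gain only $\lambda^a$. In $\ell^p$ it gains almost $\lambda^{a/p}$, which is enough for $p$ small, and the weight $W$ stays the same.

A harmonic supported on the other modes feels no randomness yet. If it has four legs, it is never resonant. If it has six or more, it gains the required factor because the radii $R_j$ of these modes shrink.

The argument needs a twist condition which is uniform in the number of excited modes. The weight $W$ provides it. A bound on $\|F\|$ controls the coefficients with no loss in the four largest legs, so it controls second derivatives in the actions. The factor $g$ turns this into an operator bound on $\ell^2$.

\subsection{Content of the paper}

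Propositions \ref{reg} and \ref{finite} are proved in Section \ref{secreg}. Section \ref{secalg} contains the calculus of series. The iterative step is in Section \ref{secstep}, and Theorem \ref{kam} is proved in Section \ref{secconv}. Section \ref{secmeas} proves Proposition \ref{transport}. An elementary lemma on integers is in Appendix \ref{app}.

\section{The regularizing normal form}\label{secreg}

\subsection{Construction and convergence}

We take $\e=1$ and work near the origin; the general case follows by rescaling $u$. Write a polynomial of order $n$ as $Q=\sum Q_{\mathbf j\mathbf l}\,u_{j_1}\cdots u_{j_n}\bar u_{l_1}\cdots\bar u_{l_n}$, with coefficients symmetric in $\mathbf j$ and in $\mathbf l$, and set $[Q]:=\sup|Q_{\mathbf j\mathbf l}|$. In a Poisson bracket, conservation of momentum fixes the contracted index. Hence $[\{Q,Q'\}]\le2nn'[Q][Q']$.

For a formal sum $G=\sum G_k$ of polynomials of order $k$, put $[G]_z:=\sum[G_k]z^{k-1}$. If $\chi$ has order $n\ge2$, then $[\ad_\chi G]_{ze^{-\delta}}\le\frac{2n}{e\delta}[\chi]_z[G]_z$, and so
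\begin{equation}\label{lie0}
\frac1{k!}[\ad_\chi^kG]_{ze^{-\delta}}\le\Big(\frac{2n[\chi]_z}\delta\Big)^k[G]_z .
\end{equation}

Start from $G^{(2)}:=\sum f_n\int|u|^{2n}dx/2\pi$. Given $G^{(n)}$, split its part of order $n$ as $P_n+Q_n$, where $Q_n$ contains the monomials with $|\Lambda\cdot\nu|\ge\gamma n^5$. Divide the coefficients of $Q_n$ by $\ii\Lambda\cdot\nu$ to obtain $\chi_n$, so that $\{\Lambda\cdot I,\chi_n\}=-Q_n$. Then set
\begin{equation}\label{rec}
G^{(n+1)}:=G^{(n)}-Q_n+\sum_{k\ge1}\ad_{\chi_n}^k\Big(\frac{G^{(n)}}{k!}-\frac{Q_n}{(k+1)!}\Big).
\end{equation}
Choose $z_2$ with $[G^{(2)}]_{z_2}\le\gamma/32$, and let $z_{n+1}:=z_ne^{-1/n^2}$. As long as $[G^{(n)}]_{z_n}\le\gamma/16$, the bound \eqref{lie0} gives
\[
[G^{(n+1)}]_{z_{n+1}}\le\Big(1+\frac1{2n^2}\Big)[G^{(n)}]_{z_n}.
\]
The product of these factors is less than $2$, so the condition holds for all $n$. Hence $[P_n]$, $[Q_n]$ and $[\chi_n]$ are at most $C^n$.

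It follows that $|X_{\chi_n}(u)|_{r'}\le C^n|u|_{r'}^{2n-1}$. Thus the compositions of the flows converge on a complex ball, to an analytic symplectic map $\Theta(u)=u+O(|u|_{r'}^3)$. The formula for $H\circ\Theta$ holds because the two sides have the same Taylor series.

Item (a) follows from $|\Lambda\cdot\nu-\Delta|\le n/2$. The number $c(\mu)$ is a symmetric coefficient times two multinomial coefficients. Deleting the four largest legs changes their product by a factor at most $n^4$. By the multinomial theorem and $\sum\jap j^{-2}<5$, what remains is at most $5^{2n}\pi_5^2$. This proves (b).

\subsection{Asymptotics of the coefficients}

We prove (c). Put $t:=\jap j$. If $t\le C_2^nN_3(\mu)^2$, then (c) follows from (b), since $\pi_5(\mu I_j)\le\pi_3(\mu)$. So assume the opposite inequality, with $C_2$ a large absolute constant. Set $L:=t/(2n)$ and $T:=\sqrt t/(5n)$.

Modify the recursion up to stage $n$ as follows: in each generator multiply the monomials with $|\Delta|>L$ by a complex number $\tau$, and keep formula \eqref{rec}. These monomials have $|\Lambda\cdot\nu|\ge L/2$. Hence the bounds above still hold for $|\tau|\le L/(2n^5)$. On this disc the difference in (c) is a polynomial in $\tau$, bounded by $C^n\pi_3(\mu)^2$. By the Schwarz lemma, it is enough to show that it vanishes at $\tau=0$.

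Let $\tau=0$, so that all monomials of all generators have $|\Delta|\le L$. Write $G^0$ for the restriction of $G$ to $u_j=\bar u_j=u_{j'}=\bar u_{j'}=0$, and set
\[
DG:=\big(\partial_{u_j}\partial_{\bar u_j}G-\partial_{u_{j'}}\partial_{\bar u_{j'}}G\big)^0 .
\]
Call a polynomial $G$ of order $k\le n$ \emph{good} if every monomial of $DG$ with $|\Delta|\le(n-k+1)L$ has $N_3\ge4^{-k}T$. The polynomial $\int|u|^{2k}$ is good, because $D$ annihilates it. Goodness is preserved by linear combinations, and by multiplying the coefficients by a function of $\nu$.

Let $G$ and a generator $\chi$ be good, of orders $k_1,k_2\ge2$. We claim that $\{G,\chi\}$ is good, if its order $k=k_1+k_2-1$ is at most $n$. Take a monomial of $D\{G,\chi\}$ with $|\Delta|\le(n-k+1)L$. It comes from a monomial of $\chi$ and a monomial of $G$, and the latter has $|\Delta|\le(n-k_1+1)L$. There are two possibilities.
\begin{itemize}
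\item One of $j,j'$ is unpaired in both monomials. Both have $|\Delta|\le t/2$, so by Lemma \ref{arith} each has four legs of size at least $T$. The bracket removes two legs and $D$ removes two more. Hence $N_3\ge T$.
\item Neither index is unpaired in either monomial. Then $I_j$ and $I_{j'}$ act as parameters, and these terms add up to $\{DG,\chi^0\}+\{G^0,D\chi\}$. By conservation of momentum, a bracket with a monomial of order $k_i$ replaces the contracted leg with legs one of which is at most $2k_i-1\le4^{k_i-1}$ times smaller. Hence $N_3\ge4^{-k}T$.
\end{itemize}
So $P_n$ is good. Its monomials have $|\Delta|\le2n^5\le L$, while $N_3(\mu)<4^{-n}T$. Thus $\mu$ does not occur in $DP_n$. This completes the proof of Proposition \ref{reg}. \qed

\subsection{Proof of Proposition \ref{finite}}

For a monomial $\mu$ of $P_n$, let $K$ be the least power of two exceeding $\max\{m,N_5\}$. There are at most four legs of size $\ge K$, and they are paired. So $\mu$ is the product of a monomial $\mu_0$, with legs smaller than $K$, and $h\le2$ actions of size $\ge K$. Both $K$ and $\pi_5$ depend only on $(\mu_0,h)$. We collect the monomials with the same $(\mu_0,h)$. Put $A:=C^n\pi_5^4$; the indices $j,k$ below run over all sizes $\ge K$.

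If $h=1$, items (b) and (c) give $c(\mu_0I_j)=v+O(A/\jap j)$, with $v=O(A)$. The sum over $j$ is then
\[
\mu_0\Big(vI_{K^*}+\sum_jO\Big(\frac A{\jap j}\Big)I_j\Big).
\]
If $h=2$, for $j\ne k$ they give $c(\mu_0I_jI_k)=v+v_k+O(A/\jap j)$, with $v=O(A)$ and $v_k=O(A/\jap k)$. By symmetry, this coefficient equals $v+v_j+v_k+O(A/\max\{\jap j,\jap k\})$. The sum is then
\[
\mu_0\Big(\frac v2I_{K^*}^2+I_{K^*}\sum_jv_jI_j+\sum_{j\ne k}O\Big(\frac A{\max\{\jap j,\jap k\}}\Big)I_jI_k+\sum_jO(A)I_j^2\Big).
\]
The terms with $h=0$ are left as they are. This defines the series.

Each new monomial has the same $\nu$ and the same $N_5,N_6,\dots$ as the old ones, and it determines $(\mu_0,h)$. Its coefficient is $O(AK/g)$, and $K\le2m\pi_5$. Conservation of momentum gives $N_1\le2nN_2$. Item (a) and Lemma \ref{arith} give $\sqrt m\le4n^3N_4$. Hence the coefficient, multiplied by $W\prod_iN_i^{-s}$, is at most
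\[
C^nm^{1-s/4}\pi_5^{5-s}\le C^n\prod_j\jap j^{-62|\nu_j|}.
\]
In the last step we used that the four largest unpaired legs have size at most $m$. Since $62p>1$, the sum of the $p$-th powers over $|\nu|\le2n$ is at most $C^n$. \qed

\section{Bounds on brackets and flows}\label{secalg}

\subsection{Preliminary bounds}

\begin{lemma}\label{weight}
{\rm(i)} Deleting a factor $I_k$ from a monomial does not increase $W$.

{\rm(ii)} Let $\mu,\mu'$ have harmonics $\nu,\nu'$, and let $l\in\Z_*$ with $(\nu_l,\nu_l')\ne(0,0)$. Assume that both monomials have a leg of size $\ge\jap l$, and that $\mu'':=\mu\mu'/I_l$ is a monomial. Then
\[
\jap l^{2s}W(\mu'')\le W(\mu)W(\mu').
\]
If $l$ is starred, $\nu_l\ne0$ and $I_l$ divides $\mu'$, the same holds with $\jap l^{2s+1}$.
\end{lemma}

\begin{proof}
For $t\ge1$ let $h_t$ be the number of legs of size $>t$. Let $\phi(h)=0,2,2,3$ for $h=0,1,2,3$, and $\phi(h)=4$ for $h\ge4$. Set $\phi_t:=4$ if $t<\sqrt m$, and $\phi_t:=\phi(h_t)$ otherwise. Set $\gamma_t:=0$ if the legs of size $>t$ are absent or form exactly a factor $I_j^2$ with $j\in\Z$, and $\gamma_t:=1$ otherwise. With $\psi_t:=s\phi_t+\gamma_t$, one has
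\[
\log W=\int_1^\infty\psi_t\frac{dt}t-\frac s4\log m .
\]

(i) The deletion does not increase $\phi_t$. If it increases $\gamma_t$, then $m\le t$ and $\phi_t$ drops from $4$ to $2$.

(ii) By symmetry assume $m\ge m'$, so that $m''\le m$ and $\jap l\le m$. We claim that
\begin{equation}\label{layer}
\psi_t''+2s\,1_{t<\jap l}+s\,1_{t<\sqrt{m'}}\le\psi_t+\psi_t' .
\end{equation}
Suppose first that $\phi_t=\phi_t'=4$. Then the left side is at most $7s+1$, and the right side is at least $8s$.

Otherwise $t\ge\sqrt{m'}$, and we compare $\phi$ and $\gamma$ separately. One has $\phi_t''+2\cdot1_{t<\jap l}\le\phi_t+\phi_t'$. For $t<\sqrt m$ this holds because $\phi_t=4$, and $\phi'_t\ge2$ if $t<\jap l$. For $t\ge\sqrt m$ it holds because $\phi$ is subadditive and
\[
\phi(h+h'-2)+2\le\phi(h)+\phi(h')\qquad\text{for }h,h'\ge1 .
\]
One also has $\gamma_t''\le\gamma_t+\gamma_t'$. Indeed, if $\gamma_t=\gamma_t'=0$, then $\jap l\le t$ and at most one of $\mu,\mu'$ has legs of size $>t$, so $\gamma''_t=0$. This proves \eqref{layer}.

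Integrating \eqref{layer} gives $\jap l^{2s}W(\mu'')\le W(\mu)W(\mu')\,(m/(m'm''))^{s/4}$. Either $m=m'$ or $m=m''$, so the last factor is at most $1$. In the starred case $\gamma_t=\gamma_t'=1$ for $t<\jap l$, so \eqref{layer} holds with $2s+1$ in place of $2s$.
\end{proof}

\begin{lemma}\label{centre}
Re-expand a series at a centre $\zeta'$, with parameters $\rho'$, $R'$ and $\sigma'\le\sigma$.

{\rm(i)} If $|\zeta'-\zeta|_*+\rho'\le\rho$, the new value of $|F|_\nu$ is at most $e^{-(\sigma-\sigma')|\nu|}(R'^\nu/R^\nu)|F|_\nu$.

{\rm(ii)} If $|\zeta'-\zeta|_*\le\rho/2$, $\rho'\le\rho/4$ and $Y$ is integrable, the new value of $\|Y\|^{(2)}$ is at most $8(\rho'/\rho)^2\sum_{d\ge2}\|Y_d\|$.

{\rm(iii)} If $Y$ is integrable, $|\xi-\zeta|_*\le\rho/2$, and $x,x'$ are finitely supported with zero sum, then
\[
\|\nabla Y(\xi)\|_\infty\le6\rho^{-1}\|Y\|,\qquad|d^2Y(\xi)[x,x']|\le C\rho^{-2}\|Y\|\,\|x\|_2\|x'\|_2 .
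\]
\end{lemma}

\begin{proof}
Item (i) follows from the binomial theorem and Lemma \ref{weight}(i). For (ii), apply (i) to $\sum_{d\ge2}Y_d$ with radius $\rho/2$, and then use homogeneity.

For (iii), re-expand at $\xi$ with radius $\rho/2$, and write $\partial_k:=\partial/\partial y_k$. The definition of $W$ gives
\[
|\partial_kY|\le\frac{2\|Y\|}{\rho\jap k},\qquad|\partial_k\partial_{k'}Y|\le\frac{8\|Y\|}{\rho^2}\Big(1_{k=k'\in\Z}+\frac1{\max\{\jap k,\jap{k'}\}}\Big).
\]
The first claim follows, since $\partial/\partial I_j=\partial_j+\sum_{K\le\jap j}\partial_{K^*}$. By Hardy's inequality, the map $(\mathsf Hx)_j:=\jap j^{-1}\sum_{\jap i\le\jap j}|x_i|$ is bounded on $\ell^2(\Z)$. Hence so is the kernel $1/\max\{\jap j,\jap{j'}\}$. To treat the starred indices, note that $|x_{K^*}|\le\sum_{\jap i<K}|x_i|$, because $x$ has zero sum. Spread $|x_{K^*}|$ evenly over the sites $K\le j<2K$. This changes the kernel by a factor at most $2$ and adds at most $2(\mathsf Hx)_j$ to $|x_j|$. The second claim follows.
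\end{proof}

We define the bracket of two series by
\[
\{u^\nu F,u^{\nu'}G\}=\ii u^\nu u^{\nu'}\Big[\sum_{l\in\Z_*}(\nu_lF\partial_lG-\nu_l'G\partial_lF)+\sum_{l\in\Z}(\nu_l^+\nu_l'^--\nu_l^-\nu_l'^+)\frac{FG}{I_l}\Big].
\]
Here $u^\nu u^{\nu'}$ is written as $u^{\nu+\nu'}$ times actions, one of which cancels the denominator $I_l$, and each remaining action is replaced with $\zeta_j+y_j$. This series represents the Poisson bracket of the two functions. In the next lemma the subscript is the value of $\sigma$.

\begin{lemma}\label{bracket}
If $F$ and $G$ have single harmonics $\nu,\nu'$ and are homogeneous of degrees $d,d'$ in $y$, then
\begin{equation}\label{br}
\|\{F,G\}\|\le3\rho^{-1}\big(|\nu|d'+|\nu'|d+|\nu||\nu'|\big)\|F\|\,\|G\| .
\end{equation}
For arbitrary series and $0<\delta\le\sigma$ one has
\begin{equation}\label{lie}
\frac1{k!}\|\ad_\chi^kF\|_{\sigma-\delta}\le\Big(\frac{12\|\chi\|_\sigma}{\rho\delta^2}\Big)^k\|F\|_\sigma .
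\end{equation}
\end{lemma}

\begin{proof}
By Lemma \ref{weight}(i), we may compute the weights as if each $\zeta_j+y_j$ were $y_j$. Such a factor then contributes $\zeta_j+\rho\jap j^{-2s}$, which by \eqref{radii} is at most the contribution $R_j^2$ of $u_j\bar u_j$. The exponent $|\nu|+d$ is subadditive. Removing $y_l$ or $u_l\bar u_l$ costs at most $\jap l^{2s}/\rho$, and Lemma \ref{weight}(ii) absorbs $\jap l^{2s}$. For $l=K^*$ there is a further factor $1/K$, and $\sum_K|\nu_{K^*}|/K\le2|\nu|$. This proves \eqref{br}.

Summing over $d,d'$, and using that $\ell^p$ is a convolution algebra for $p\le1$, we get
\[
\|\{F,G\}\|_\sigma\le(\rho\delta\delta')^{-1}\|F\|_{\sigma+\delta}\|G\|_{\sigma+\delta'} .
\]
Apply this $k$ times, with losses $\delta/(2k)$ on the first argument and $\delta/2$ on $\chi$. This gives \eqref{lie}.
\end{proof}

\subsection{Flows and elimination of harmonics}

From now on $B$ is a box of small scale $\rho$. Constants do not depend on $\rho$, $B$ or $\tilde\Lambda$.

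\begin{lemma}\label{flow}
Let $\theta:=\rho^{-1.01}\|F\|_B$ and $s+1\le r'\le r$. On $\cD_B(1)$ one has
\[
|F|\le\|F\|_B,\qquad w_l|(X_F)_l|\le\theta R_l,\qquad|\{I,F\}|_*\le\theta\rho,\qquad|X_F|_{r'}\le\theta|u|_{r'} .
\]
Hence, for complex $\tau$ with $t+|\tau|\theta<1$, the flow $\Phi^\tau_F$ is analytic and maps $\cD_B(t)$ into $\cD_B(t+|\tau|\theta)$. It moves the actions by at most $|\tau|\theta\rho$, and $|\Phi_F^\tau(u)-u|_{r'}\le(e^{|\tau|\theta}-1)|u|_{r'}$.
\end{lemma}

\begin{proof}
One always has $W\ge m^{2s+2}$. Moreover $W\ge\jap k^{2s}$ if the monomial contains $I_k$, and $W\ge K^{2s+1}$ if it contains $I_{K^*}$. So, for $|y|_*\le\rho$,
\begin{equation}\label{point}
R^\nu|F_\nu(y)|\le m^{-2s-2}e^{-\sigma|\nu|}|F|_\nu,\qquad R^\nu\Big|\frac{\partial F_\nu}{\partial I_l}\Big|\le\frac C{\sigma\rho}|F|_\nu .
\end{equation}
This gives the bounds on $F$ and on $\{I_l,F\}=-\ii\sum\nu_lu^\nu F_\nu$. Next,
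\[
(X_F)_l=\ii\sum_\nu\nu_l^-\frac{u^\nu}{\bar u_l}F_\nu+\ii u_l\sum_\nu u^\nu\frac{\partial F_\nu}{\partial I_l}.
\]
The second sum is controlled by \eqref{point}. In the first, conservation of momentum shows that $w_l$ is at most the product of the $w_j$ over the other legs of $u^\nu$. It also shows that one of these legs, $k$, has $\jap l\le|\nu|\jap k$. Since $R_l^2,R_k^2\ge\rho m^{-2s}$, we obtain
\[
w_l\Big|\frac{u^\nu}{\bar u_l}\Big|\le\frac{m^{2s}R^\nu}\rho\min\big\{R_l,\ |\nu|^{r'}\jap l^{-r'}|u|_{r'}\big\}.
\]
We sum over $\nu$ with \eqref{point}, and use $C\sigma^{-r-1}\le\rho^{-0.01}$. Finally, $X_F$ is locally bounded with analytic components, hence analytic, in the interior of $\cD_B(1)$. The claims on the flow follow by integration.
\end{proof}

\begin{lemma}\label{elim}
Let $\mathcal H=\tilde\Lambda\cdot I+Z+P$ be real, with $Z$ integrable, and $\Omega=\tilde\Lambda+\nabla Z$. Let $Q$ be the part of $P$ on a symmetric set of non-zero harmonics satisfying $|\Omega(\zeta)\cdot\nu|\ge\Gamma|\nu|$. Assume that $\|Z\|^{(2)}_{B+}\le\Gamma\rho/6$ and $\|P\|_{B+}\le\Gamma\rho^{1.05}$. Then there is a real $\chi$ with $\|\chi\|_{B+}\le\|P\|_{B+}/\Gamma$ such that, on $\cD_B(3/4)$,
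\[
\mathcal H\circ\Phi_\chi=\mathcal H-Q+\hat P,\qquad\|\hat P\|_B\le\frac{C\|P\|_{B+}^2}{\sigma^2\,\Gamma\rho}.
\]
\end{lemma}

\begin{proof}
On series with harmonic $\nu$, the operator $\{\tilde\Lambda\cdot I+Z,\cdot\}$ equals $-\ii\Omega(\zeta)\cdot\nu+\sum_{d\ge2}\{Z_d,\cdot\}$. By \eqref{br}, the sum has norm at most $\Gamma|\nu|/2$. A Neumann series therefore solves $\{\tilde\Lambda\cdot I+Z,\chi\}=-Q$ with the stated bound. The solution is real by uniqueness. Taylor's formula along the flow gives
\[
\hat P=\sum_{k\ge1}\ad_\chi^k\Big(\frac P{k!}-\frac Q{(k+1)!}\Big).
\]
Indeed, the Taylor remainders tend to zero by Lemma \ref{flow} and \eqref{lie} with $\delta=\sigma/100$. The bound on $\hat P$ also follows from \eqref{lie}.
\end{proof}

\section{Resonances and small divisors}\label{secstep}

Call $(B,\mathcal H)$ \emph{admissible} if it satisfies the hypotheses of Theorem \ref{kam}, with $\kappa/20$ in place of $\kappa/40$ in (K2) and $1$ in place of $2$ in (K3). Fix an admissible pair of scale $\rho$, and set
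\[
\lambda:=\rho^{1/50},\qquad\rho':=\lambda\rho,\qquad\rho'':=\lambda^{9/10}\rho,\qquad\Gamma:=\rho'^{\,1-2\eta},\qquad\cS:=\cS(\rho'').
\]
We write $\nu_\cS$ and $\nu_{\cS^c}$ for the restrictions of $\nu$ to $\cS$ and to its complement.

\begin{lemma}\label{slab}
Let $\nu\in\Z^\Z$ be finitely supported, with zero sum, $\nu_\cS\ne0$ and $|\nu_{\cS^c}|\le5$. Then
\[
\PP\big(|\Omega(\xi)\cdot\nu|\le2\Gamma|\nu|\ \big|\ B\big)\le|\nu|\,\lambda^{0.08}.
\]
\end{lemma}

\begin{proof}
Let $z_j:=\operatorname{sgn}(D_j)\nu_j$ for $j\in\cS$. Let $x$ be the orthogonal projection of $z$ on the vectors of $\R^\cS$ with zero sum. Since $\|z\|_2\ge1$ and at most one $D_j$ is positive, one has
\[
\|\nu\|_2\le6\|z\|_2,\qquad\Big|\sum z_j\Big|\le5+2\|z\|_\infty\le7\|z\|_2 .
\]
Thus $\|x-z\|_2\le7|\cS|^{-1/2}\|z\|_2$. For $\rho$ small $|\cS|$ is large, and (K2) gives, throughout $B$,
\[
d^2Z[x,\nu]\ge\Big(\kappa-\frac7{\kappa\sqrt{|\cS|}}-\frac{6\kappa}{20}\Big)\|z\|_2^2\ge\frac\kappa2\|x\|_2 .
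\]
In particular $x\ne0$. The event in the statement therefore meets each line parallel to $x$ in a set of length at most $8\Gamma|\nu|/\kappa$.

Fix the $\xi_j$ with $j\notin\cS$. The others have conditional density $\prod_{j\in\cS}\varrho_j$, which we extend by zero. Its supremum on a line is at most half its variation on that line. The integral of these variations over all lines parallel to $x$ is at most $\sum_j\operatorname{Var}\varrho_j$. Each $\varrho_j$ is monotone on its support, so $\operatorname{Var}\varrho_j=2\sup\varrho_j$. Moreover $|B_j|\ge\ell_j(\rho'')/2$ for $j\in\cS$. By (H) and \eqref{few}, the probability is at most
\[
C\,\Gamma|\nu|\,\rho''^{\,-1-\eta}\le C|\nu|\,\lambda^{1/10}\rho'^{\,-3\eta}\le|\nu|\,\lambda^{0.08},
\]
where we used $\rho'=\lambda^{51}$.
\end{proof}

\begin{prop}[\textbf{Iterative step}]\label{step}
There is a family of boxes $B'\subset B$ of scale $\rho'$, of total conditional probability at least $1-\lambda^{0.02}$, with the following property. For each of them there is a real $\chi$ with $\|\chi\|_{B'}\le\rho'^{\,1.05}$ such that
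\[
\mathcal H\circ\Phi_\chi=\tilde\Lambda\cdot I+Z'+P',\qquad Z':=Z+\jap P,
\]
on $\cD_{B'}(3/4)$, and $Z',P'$ satisfy {\rm(K1)} on $B'$.
\end{prop}

\begin{proof}
Let $B'\subset B$ be any box of scale $\rho'$, with centre $\zeta'$. One has $R_j'\le R_j$ and $\sigma=1.02\,\sigma'$. So Lemma \ref{centre} gives
\[
\|P\|_{B'+}\le\rho^{2.1}=\lambda^3\rho'^{\,2},\qquad\|Z\|^{(2)}_{B'+},\ \|Z'\|^{(2)}_{B'+}\le16\lambda^2\rho^{2-\eta}\le\rho'^{\,2-\eta}.
\]
Call $\nu\ne0$ \emph{resonant for $B'$} if $|\Omega(\zeta')\cdot\nu|<\Gamma|\nu|$. Apply Lemma \ref{elim} on $B'$ to all other non-zero harmonics. Since $\Gamma\ge\rho'$, we get
\[
\|\chi\|_{B'}\le\lambda^3\rho'\le\rho'^{\,1.05},\qquad\|\hat P\|_{B'}\le C\sigma^{-2}\lambda^3\rho^{2.1}.
\]
By (K3), every resonant harmonic has $|\nu|\ge6$. Hence $P'=\hat P+P^{\rm I}+P^{\rm II}$, where $P^{\rm I}$ contains the resonant harmonics of $P$ with $|\nu_{\cS^c}|\ge6$, and $P^{\rm II}$ those with $|\nu_{\cS^c}|\le5$ and $\nu_\cS\ne0$.

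For $j\notin\cS$ one has $\max J_j\le C_0\rho''$. Then \eqref{smallR} gives $R_j'/R_j\le C(\rho''/\rho)^{2/5}=C\lambda^{0.36}$. By Lemma \ref{centre}(i),
\[
\|P^{\rm I}\|_{B'}\le C\lambda^{2.16}\rho^{2.1}.
\]

By Lemma \ref{centre}(iii), applied to $\sum_{d\ge2}Z_d$, the function $\Omega\cdot\nu$ differs on $B'$ from its value at $\zeta'$ by at most $6|\nu|\rho'^{\,1-\eta}\le\Gamma|\nu|$. So, if $\nu$ is resonant for $B'$, the whole box $B'$ lies in the event of Lemma \ref{slab}. The numbers $|P|_\nu$, computed with the parameters of $B$, do not depend on $B'$. Averaging over $B'$, we find
\[
\mathbb E\big(\|P^{\rm II}\|_{B'}^p\,\big|\,B\big)\le\lambda^{0.08}\sum_\nu|\nu|\,e^{-p(\sigma-\sigma')|\nu|}|P|_\nu^p\le\lambda^{0.07}\rho^{2.1p}.
\]
Since $3p=0.05$, Markov's inequality gives $\|P^{\rm II}\|_{B'}\le\lambda^3\rho^{2.1}$ outside conditional probability $\lambda^{0.02}$. For these boxes
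\[
\|P'\|_{B'}\le C\lambda^{2.16}\rho^{2.1}\le\rho'^{\,2.1}.\qedhere
\]
\end{proof}

\section{Convergence of the iteration}\label{secconv}

We prove Theorem \ref{kam}. Let $\rho_0:=\rho$, $\rho_{n+1}:=\rho_n^{51/50}$ and $\vartheta_n:=\rho_n^{0.04}$.

\subsection{The set of good actions}

Apply Proposition \ref{step} repeatedly, each time to all the boxes retained at the previous step. Along a chain $B=B^0\supset B^1\supset\cdots$ we obtain flows $\Phi_n$, $n\ge1$, and Hamiltonians
\[
\mathcal H_n=\tilde\Lambda\cdot I+Z^n+P^n,\qquad Z^n=Z+\sum_{k<n}\jap{P^k}.
\]
By Lemma \ref{centre}(iii), the term $\jap{P^k}$ changes the gradient by $O(\rho_k^{1.1})$ and the form in (K2) by $O(\rho_k^{0.1})$. So all the pairs $(B^n,\mathcal H_n)$ are admissible. Moreover $\Omega^n(\xi):=\tilde\Lambda+\nabla Z^n(\xi)$ converges to some $\omega$, with
\[
\|\omega-\Omega^n(\xi)\|_\infty\le C\rho_n^{1.1}\le\rho_{n+1}.
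\]

From each retained box $B^n$ we remove the points for which some $\xi_j$, $j\in\cS(\rho_n)$, is at distance less than $\rho_n^{1.03}$ from an endpoint of $B^n_j$. By (H) and \eqref{few}, this costs conditional probability at most $\rho_n^{0.02}$. The points which survive all the steps form a compact set, of conditional probability at least $1-\rho^{2\eta}$ in $B$.

Let $\nu\ne0$ be a finitely supported integer vector with zero sum. If $\omega\cdot\nu=0$, then $|\Omega^n(\xi)\cdot\nu|\le\rho_{n+1}|\nu|$ for all $n$. For $n$ large Lemma \ref{slab} applies to $\nu$, so this event has probability zero. We remove these countably many null sets. We then take for $\cG$ a compact subset of what is left, with $\PP(\cG\,|\,B)\ge1-\rho^\eta$. This gives item 3.

\subsection{The invariant tori}

Fix $\xi\in\cG$ and write $\cD_n:=\cD_{B^n}$. One has $\cD_{n+1}(t)\subset\cD_n(t)$ for $t\ge1/3$. Lemma \ref{flow} applies to the generator of $\Phi_n$ with $\theta\le\vartheta_n$. Hence $\Psi_{k,n}:=\Phi_k\circ\dots\circ\Phi_n$ is analytic and symplectic. It maps $\cD_n(1/2)$ into $\cD_k(2/3)$ and $\cD_n(1/3)$ into $\cD_k(1/2)$. Moreover
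\begin{equation}\label{close}
|\Psi_{k,n}(u)-u|_{r'}\le2\vartheta_k|u|_{r'},\qquad|I(\Psi_{k,n}(u))-I(u)|_*\le2\rho_k^{1.04},
\end{equation}
and $\mathcal H_n=\mathcal H\circ\Psi_{1,n}$ on $\cD_n(1/2)$.

Let $I(v)=\xi$. The map $\tau\mapsto\Psi_{k,n}(\Phi_{n+1}^\tau(v))$ is analytic and bounded in $\cX_r$ for $|\tau|<1/(4\vartheta_{n+1})$. By the Schwarz lemma,
\[
|\Psi_{k,n+1}(v)-\Psi_{k,n}(v)|_r\le C\vartheta_{n+1}.
\]
So $\Psi_{k,n}$ converges, uniformly on $\cT$, to a map $\Psi_{k,\infty}$. At each scale the parts of $\cG$ in different boxes are finitely many disjoint compact sets. Hence all these maps are continuous on $\cT$, in the topology of $\cX_{s+1}$. Set $\Psi:=\Psi_{1,\infty}$. Item 1 follows from \eqref{close}.

Suppose that $\Psi(v)=\Psi(v')$ with $I(v)=I(v')$. Since $\Psi_{1,k-1}$ is injective, $\Psi_{k,\infty}(v)=\Psi_{k,\infty}(v')$ for every $k$. Letting $k\to\infty$ in \eqref{close} gives $v=v'$.

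Finally let $v^n(t):=(e^{\ii\Omega^n_j(\xi)t}v_j)_j$. This is a $C^1$ curve in $\cX_{s+1}$, and $\dot v^n=X_{\mathcal H_n}(v^n)-X_{P^n}(v^n)$. Hence $u^n:=\Psi_{1,n}(v^n)$ satisfies
\[
\dot u^n=X_{\mathcal H}(u^n)-d\Psi_{1,n}(v^n)X_{P^n}(v^n).
\]
The domain $\cD_n(1/2)$ contains the ball of $\cX_{s+1}$ with centre $v^n(t)$ and radius $\rho_n/C$. So Cauchy's estimate gives $\|d\Psi_{1,n}(v^n)\|\le C/\rho_n$. By Lemma \ref{flow}, $|X_{P^n}(v^n)|_{s+1}\le C\rho_n^{1.09}$. The last term therefore tends to zero, uniformly in $t$. On the other hand $u^n(t)\to\Psi((e^{\ii\omega_jt}v_j)_j)$ in $\cX_{s+1}$, locally uniformly in $t$. Passing to the limit in the integrated equation for each Fourier coefficient gives item 2. \qed

\section{Measure estimates for the initial data}\label{secmeas}

We prove Proposition \ref{transport}. The formal density of $\GG$ is $e^{-E}$, with $E:=\sum(1+j^2)^SI_j$. Although $E$ is almost surely infinite, its variation along our flows is small. Estimates of this kind are standard in the study of quasi-invariant Gaussian measures \cite{Tz,Kn}. Recall that $r=S-1/4$.

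\subsection{Energy estimates}

Let $\|\chi\|_B\le\rho^{1.05}$. The two largest legs of $u^\nu$ have sizes $m$ and at least $m/|\nu|$. As in the proof of Lemma \ref{flow}, on $\cD_B(1)$ one has
\[
m^{2S}|u^\nu|\le|\nu|^r|u|_r^2\,m^{2s+1/2}R^\nu/\rho .
\]
Together with \eqref{point}, this gives
\begin{equation}\label{en1}
|\{E,\chi\}|\le\rho^{0.04}|u|_r^2 .
\end{equation}

Now consider a generator $\chi_n$ of Proposition \ref{reg}. For any monomial of order $n$,
\[
\Big|\sum_j(1+j^2)^S\nu_j\Big|\le CnN_1^{2S-2}\big(|\Delta|+N_3^2\big).
\]
Indeed, if the two largest legs are $u_j$ and $\bar u_k$, this follows from the mean value theorem and $|j^2-k^2|\le|\Delta|+2nN_3^2$. If they are of the same kind, then $N_1^2\le|\Delta|+2nN_3^2$.

The symmetric coefficients of $\chi_n$ are at most $C^n/(1+|\Delta|)$. So those of $\{E,\chi_n\}$ are at most $C^n(N_1N_2)^{S-1}N_3^2$. By Young's inequality,
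\begin{equation}\label{en2}
|\{E,\chi_n\}|\le C^n\|u\|_{H^{S-1}}^2\Big(\sum_j\jap j^2|u_j|\Big)^{2n-2}\le C^n|u|_r^{2n}.
\end{equation}

\subsection{Proof of Proposition \ref{transport}}

If continuous maps $T_L$ converge to $T$ uniformly on a compact set $A\subset\cX_{s+1}$, then
\begin{equation}\label{usc}
\GG(T(A))\ge\limsup_L\GG(T_L(A)).
\end{equation}
Indeed, $T_L(A)$ eventually lies in any neighbourhood of the compact set $T(A)$.

Let $A$ and $\chi$ be as in the proposition, and let $\Pi_L$ be the projection on the modes $|j|\le L$. For $L$ large, $\Pi_LA\subset\cD_B(2/3)$, and the flow of $\chi\circ\Pi_L$ obeys the bounds of Lemma \ref{flow}. Its time-one map $T_L$ acts on finitely many modes, independently of the others, and preserves Lebesgue measure. By \eqref{en1} it changes $E\circ\Pi_L$ by at most $C\rho^{0.04}$. Thus $\GG(T_L(A))\ge e^{-C\rho^{0.04}}\GG(A)$.

The trajectories are bounded in $\cX_r$, and $X_\chi$ is Lipschitz in $\cX_{s+1}$ near them. By Gronwall's lemma, $T_L\to\Phi_\chi$ uniformly on $A$. Then \eqref{usc} gives
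\begin{equation}\label{one}
\GG(\Phi_\chi(A))\ge e^{-C\rho^{0.04}}\GG(A).
\end{equation}
With \eqref{en2} in place of \eqref{en1}, the same argument shows that $\Phi_{\e^{n-1}\chi_n}$ loses at most a factor $\exp(-C^n\e^{n-1})$. Composing these flows and using \eqref{usc} gives the bound for $\Theta$.

It remains to consider $\Psi$. Each $\Psi_{1,n}$ is injective on the whole of $\cT$. Indeed, by \eqref{close} and the removal of the boundary layers, the point $\Psi_{k,n}(v)$ determines the box $B^k$. Hence it determines $\Phi_k$, and then $\Psi_{k+1,n}(v)$.

Now split $\cT$ into finitely many compact pieces, according to the box $B^n$, and apply \eqref{one} $n$ times to each piece. This gives
\[
\GG(\Psi_{1,n}(\cT))\ge\exp\Big(-C\sum_{k\ge1}\vartheta_k\Big)\GG(\cT)\ge(1-\rho^\eta)\,\GG(\cT).
\]
A last use of \eqref{usc} concludes the proof. \qed

\appendix

\section{A technical lemma}\label{app}

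The following is a variant of a well-known computation (compare refs.~\cite{KP,Bo}).

\begin{lemma}\label{arith}
Let $\mu$ be a monomial with harmonic $\nu\ne0$. Then $|\nu|$ is even, $|\nu|\ge4$, and
\[
m\le|\Delta|+3|\nu|^2N_4^2 .
\]
If $|\nu|=4$, then $|\Lambda\cdot\nu|\ge1$. If $|\nu|=6$ and $\Lambda\cdot\nu=0$, then $|\nu_0|\le2$.
\end{lemma}

\begin{proof}
The first two claims follow from the definition of $\cN$. Let $A_1$ and $A_2$ be the contributions of the three largest unpaired legs to $\sum j\nu_j$ and to $\Delta$. Then $|A_1|\le|\nu|N_4$ and $|A_2|\le|\Delta|+|\nu|N_4^2$.

If the three legs are of the same kind, then $m^2\le|A_2|$. Otherwise, up to a sign, $A_1=a-b-c$ and $A_2=a^2-b^2-c^2$, with $a\ne b$ and $a\ne c$. Then
\[
A_1^2+A_2=2(a-b)(a-c),
\]
and hence $|a-b|+|a-c|\le A_1^2+|A_2|$. Each of $|a|,|b|,|c|$ is at most $|a-b|+|a-c|+|A_1|$. This proves the bound on $m$.

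If $|\nu|=4$, the same identity gives $|\Delta|=2|a-b||a-c|\ge2$, while $|V\cdot\nu|\le1$.

Finally let $|\nu|=6$ and $\Lambda\cdot\nu=0$. Then $|\Delta|\le3/2$. Since $\Delta\equiv\sum j\nu_j=0$ modulo $2$, we get $\Delta=0$. If $|\nu_0|=3$, the other three legs would have non-zero indices and be of the same kind, which gives $\Delta\ne0$.
\end{proof}

\end{document}
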